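\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\tr}{\mathrm{tr}}

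\begin{document}

\title[Griffiths groups of modular Jacobians]{Twisted diagonal cycles in Griffiths groups of modular Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Griffiths groups of the modular Jacobian $J_0(N)$ over $\Qb$ have infinite rank in all codimensions from $2$ to $\dim J_0(N)-1$, for every prime $N>2\cdot 10^{10}$, for every sufficiently large square-free $N$, and for all but $O(\log x)$ of the levels $N\leq x$. The same holds for one-cycles on $X_0(N)^3$. The cycles are quadratic twists of the diagonal cycle of Gross, Kudla, and Schoen, and we show that the twists by a set of primes of positive density have infinite order modulo algebraic equivalence. The proof combines a congruence modulo $2$ between twisted and untwisted cycles with a formula for the ramification of the mod $2$ Abel--Jacobi class in terms of supersingular points. We also obtain Griffiths groups of infinite rank for products of at most three simple abelian varieties without complex multiplication, each of arbitrarily large dimension.
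\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Diagonal cycles}

Let $X$ be a smooth projective curve with a base point. Gross and Schoen \cite{GS} modified the small diagonal of $X^3$ so as to make it null-homologous. The image of their cycle in the Jacobian is closely related to the cycle $X-[-1]_*X$ of Ceresa \cite{Ce}. When $X$ is a modular curve, the Hecke components of the modified diagonal are indexed by triples of newforms of weight $2$, and Gross and Kudla \cite{GK} conjectured that their heights compute central derivatives of triple product $L$-functions.

Kerr, Li, Qiu, and Yang \cite{KLQY} showed that the Ceresa cycle and the modified diagonal of $X_0(N)$ have infinite order in the Chow group once $N$ is large. Lupoian and Rawson \cite{LR} determined the prime levels for which the Ceresa cycle has this property. These results concern a single cycle modulo rational equivalence. On the other hand, a triple product $L$-function has infinitely many quadratic twists, and typically half of them vanish at the centre because of their sign. The conjectures of Beilinson and Bloch \cite{Be,Bl} then call for infinitely many independent cycles on the fixed variety $X_0(N)^3$, and for most triples of newforms these should remain independent modulo algebraic equivalence. In this article we construct an infinite independent family of this kind.

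\subsection{Infinite generation of Griffiths groups}

For a smooth projective variety $Y$ over an algebraically closed field, let $\Gr_k(Y)$ denote the Griffiths group of $k$-cycles, that is, the quotient of the null-homologous $k$-cycles by the algebraically trivial ones. Clemens \cite{Cl} discovered that it can have infinite rank, his example being the very general quintic threefold. Nori \cite{No} treated the very general abelian threefold, and Voisin \cite{Vo} the very general deformation of a non-rigid Calabi--Yau threefold. All three proofs use the variation of $Y$ in moduli.

Fewer examples are available over $\Qb$. Complex multiplication cycles span subgroups of infinite rank on Kuga--Sato varieties, by the work of Schoen \cite{Sch86}, Besser \cite{Bes}, and Lilienfeldt \cite{Li1}. Among abelian varieties, the cube of the Fermat cubic has been studied by Schoen \cite{Sch02} and Scavia \cite{Sca}. Very recently, Shnidman and Sweeting \cite{SS1,SS2} have proved non-vanishing results for modified diagonal classes by means of semistable reduction, and have deduced that the cubes of many elliptic curves have infinite dimensional Griffiths groups. In these abelian examples the cycles are Ceresa cycles of infinitely many curves of genus $3$, whose Jacobians are isogenous to the given threefold. This supply of cycles is special to dimension $3$. It gives information about $J_0(N)$ only when $J_0(N)$ happens to contain a suitable abelian threefold.

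\subsection{Main results}

\subsubsection{Setup}

Let $X=X_0(N)$ and $J=J_0(N)$, both over $\Q$. Let $p\equiv 1 \pmod 4$ be a prime not dividing $N$. An elliptic curve with a $\Gamma_0(N)$-structure and three distinct subgroups of order $p$ has three quotients, which define a point of $X^3$. The Weil pairing divides the moduli space of such data into two halves over $\Q(\sqrt p)$. We write $\Delta_p$ for the difference of their images in $X^3$, and $\Delta_p^\circ$ for the Gross--Schoen modification of $\Delta_p$ with respect to the cusp $\infty$ (see Section \ref{s:cycles}).

Call an integer \emph{admissible} if it has the form $\ell M$, where $\ell$ is an odd prime not dividing $M$.

\subsubsection{Quadratic twists of the diagonal}

\begin{theorem}\label{thm:twists}
There is an effectively computable constant $N_0$ with the following property. Let $N$ be an admissible integer with $N\geq N_0$, or a prime with $N>2\cdot 10^{10}$. Then there is a set $\cP$ of primes of positive density such that the cycles $\Delta_p^\circ$, for $p\in\cP$, are linearly independent in $\Gr_1(X_0(N)^3_{\Qb})\otimes\Q$.
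\end{theorem}

\subsubsection{Griffiths groups of modular Jacobians}

\begin{theorem}\label{thm:jac}
Let $N$ be as in Theorem \ref{thm:twists}, and let $A$ be an abelian variety over $\Q$ having $J_0(N)$ as an isogeny factor. Then $\Gr_k(A_{\Qb})$ has infinite rank for all $1\leq k\leq \dim A-2$. A subgroup of infinite rank is generated by cycles defined over real quadratic fields.
\end{theorem}

\begin{remark}
The Griffiths groups vanish for all other values of $k$. The theorem applies to $J_0(N')$ and $J_1(N')$ for every multiple $N'$ of $N$, and pulling back the cycles of Theorem \ref{thm:twists} shows that $\Gr_1(X_0(N')^3_{\Qb})$ has infinite rank as well. This covers every square-free $N'\geq N_0$, and every $N'\geq N_0^2$ with two distinct odd prime factors. Apart from finitely many, the levels which we do not treat are the powers of $2$ and the integers $2^a\ell^b$ with $2^a\ell<N_0$. There are $O(\log x)$ such levels up to $x$. Some lower bound on the level is necessary, as $X_0(N)$ must have genus at least $3$, but we have made no attempt to optimise ours.
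\end{remark}

\subsubsection{Factors of large dimension}

The third result shows that elliptic curves and other factors of small dimension do not account for Theorem \ref{thm:jac}.

\begin{theorem}\label{thm:large}
Let $d\geq 1$. For every sufficiently large prime $N$, the Jacobian $J_0(N)$ has a quotient $A$ which is a product of at most three simple abelian varieties, each of dimension greater than $d$, such that $\Gr_k(A_{\Qb})$ has infinite rank for all $1\leq k\leq\dim A-2$.
\end{theorem}

\begin{remark}
By a theorem of Ribet \cite{Ri75}, the simple factors of $J_0(N)$ for $N$ prime are absolutely simple, and their endomorphism algebras over $\Qb$ are totally real fields. In particular they do not have complex multiplication.
\end{remark}

\subsection{Strategy}

Write $N=\ell M$. To a null-homologous one-cycle on $X^3$ we attach a \emph{residue} in $J[2]^{\otimes 3}$, by evaluating its $2$-adic Abel--Jacobi cocycle on the square of a generator of tame inertia at $\ell$. If the cycle has finite order modulo algebraic equivalence, then its residue is killed by an explicit polynomial in the Hecke operators at a small prime $q$. The two halves of $\Delta_p$ add up to a Hecke translate of the diagonal, and their sum and difference agree modulo $2$. Since $T_p$ takes only finitely many values on $J[2]$, one non-vanishing statement about the residue of the diagonal will therefore serve for a positive proportion of all primes $p$. This residue turns out to be the trilinear form $\sum_s n_s\phi_1(s)\phi_2(s)\phi_3(s)$ on divisors supported on the supersingular points in characteristic $\ell$. The required non-vanishing can then be read off from any large ball in the $q$-isogeny graph which is a tree.

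Several ingredients have precedents. The use of a Frobenius element to bound the order of a torsion Abel--Jacobi class goes back to Bloch \cite{Bl}. It is combined with the Galois action on an infinite family of cycles in \cite{Sch86} and \cite{Li1}. Twisted diagonals were introduced by Darmon and Rotger \cite{DaRo}, and a quadratic twist on $X_0(p)^3$ is studied in \cite{Li2}. Congruences modulo $2$ have been used to propagate non-vanishing through quadratic twists for Heegner points \cite{KL} and for modular symbols \cite{KN}. Zharkov \cite{Zh} and Corey, Ellenberg, and Li \cite{CEL} related the Ceresa class to the dual graph of a degeneration; see also \cite{SS1}. Our formula for the residue is the arithmetic counterpart of the value of the mod $2$ Johnson homomorphism on the square of a Dehn twist (cf.\ \cite{Sa}). We prove it directly, since the argument cannot afford to lose a factor of $2$.

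\subsection{Outline}

Section \ref{s:cycles} introduces the twisted cycles and computes the sum of their two halves. In Section \ref{s:aj} we define the residue and derive a necessary condition for a cycle to be torsion modulo algebraic equivalence. The residue of the diagonal is computed in Section \ref{s:residue}. Section \ref{s:isog} contains the calculation in the supersingular isogeny graph. The three theorems are proved in Section \ref{s:final}.

\subsection{Notations and conventions}

Number fields are subfields of $\Qb$, and an embedding $\Qb\subset\Qb_r$ is fixed for every prime $r$. We write $G_F$ for the absolute Galois group of a field $F$, and $\bar Y$ for the base change of a variety $Y$ to an algebraic closure. Cohomology is \'etale cohomology or continuous Galois cohomology. Frobenius elements are arithmetic. For an abelian variety $B$, the rational $2$-adic Tate module is denoted by $V_2B$. From now on, $N=\ell M$ with $\ell$ an odd prime not dividing $M$, and $q$ is the least odd prime not dividing $N$.

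\section{Twisted diagonal cycles}\label{s:cycles}

\subsection{Modified cycles}

Let $e\in X(\Q)$ be the cusp $\infty$, and let $\epsilon_i:X^3\to X^3$ replace the $i$-th coordinate by $e$. For a one-cycle $W$ on $X^3_F$, put
\[
W^\circ:=(1-\epsilon_{1*})(1-\epsilon_{2*})(1-\epsilon_{3*})W.
\]
The operator $W\mapsto W^\circ$ is an idempotent correspondence which commutes with permutations of the factors. On $2$-adic homology, it is the projector onto the K\"unneth summands $H_a\otimes H_b\otimes H_c$ with $a,b,c\geq 1$. It therefore kills $H_2(\bar X^3)$, so that $W^\circ$ is null-homologous, and it projects $H_3(\bar X^3)$ onto $H_1(\bar X)^{\otimes 3}$. If $\Delta$ denotes the small diagonal, then $\Delta^\circ$ is the cycle of \cite{GS}.

Let $p\nmid N$ be a prime. For $P\in\Z[t_1,t_2,t_3]$, we write $P[T_p]$ for the correspondence on $X^3$ obtained by substituting for $t_i$ the Hecke correspondence $T_p$ on the $i$-th factor. Since $T_p$ has degree $p+1$ and $T_p(e)=(p+1)e$, we have $(P[T_p]W)^\circ=P[T_p]W^\circ$. The polynomial
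\[
\cE:=t_1t_2t_3-t_1^2-t_2^2-t_3^2
\]
will appear twice, for different reasons.

\subsection{Quadratic twists}

Let $p\equiv1\pmod 4$ be a prime not dividing $N$. Let $Y_p$ be the smooth compactification of the coarse moduli space over $\Q$ of tuples $(E,C;D_1,D_2,D_3)$, where $E$ is an elliptic curve, $C$ is a cyclic subgroup of order $N$, and $D_1,D_2,D_3$ are distinct subgroups of order $p$. The three quotients $E/D_i$, equipped with the images of $C$, define a morphism $u:Y_p\to X^3$.

There are generators $P_i\in D_i$ with $P_1+P_2+P_3=0$, unique up to a common scalar. The Weil pairing $\langle P_1,P_2\rangle$ is thus a primitive $p$-th root of unity, well defined up to the action of the squares in $\F_p^\times$. This gives a morphism $Y_p\to\Spec\Q(\sqrt p)$. Over $\Q(\sqrt p)$ we obtain a decomposition $Y_p=Y_p^+\sqcup Y_p^-$, whose two parts are exchanged by $\Gal(\Q(\sqrt p)/\Q)$.

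\begin{definition}
Put $\Delta_p^\pm:=u_*[Y_p^\pm]$ and $\Delta_p:=\Delta_p^+-\Delta_p^-$.
\end{definition}

The group $G_\Q$ acts on $\Delta_p$ through the quadratic character $\chi_p$ of $\Q(\sqrt p)$. A permutation of the $D_i$ either fixes or inverts $\langle P_1,P_2\rangle$. As $-1$ is a square modulo $p$, the cycle $\Delta_p$ is invariant under all permutations of the factors of $X^3$.

\begin{proposition}\label{prop:trace}
We have $\Delta_p^++\Delta_p^-=\cE[T_p]\Delta+2(p+1)\Delta$.
\end{proposition}

\begin{proof}
If we allow all triples $(D_1,D_2,D_3)$, distinct or not, we obtain the cycle $(t_1t_2t_3)[T_p]\Delta$. The triples with $D_1=D_2=D_3$ contribute $(p+1)\Delta$. Consider next the triples with $D_1=D_2$. Passing to the dual isogeny, we may parametrise them by the curve $E'=E/D_1$ with its level structure, together with a chain of two $p$-isogenies $E'\to E\to E/D_3$. They therefore contribute $(t_3^2)[T_p]\Delta$. The result follows by inclusion and exclusion.
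\end{proof}

\section{The 2-adic Abel--Jacobi map}\label{s:aj}

\subsection{Basic properties}

Let $Y$ be a smooth projective variety of dimension $n$ over a number field $F$. The cycle class map and the Hochschild--Serre spectral sequence give a homomorphism
\[
\AJ:\CH_k(Y)_0\longrightarrow H^1\big(F,H_{2k+1}(\bar Y,\Z_2)(-k)\big),\qquad H_{2k+1}(\bar Y,\Z_2)(-k):=H^{2n-2k-1}(\bar Y,\Z_2(n-k)),
\]
defined on null-homologous cycles. It is compatible with correspondences and with extensions of $F$ (see \cite{Ja}). Put
\[
L:=H_1(\bar X,\Z_2)^{\otimes3}(-1),\qquad V:=L\otimes\Q_2.
\]
By Section \ref{s:cycles}, every one-cycle $W$ on $X^3_F$ has a class
\[
c(W):=\AJ(W^\circ)\in H^1(F,L),
\]
and $c(P[T_p]W)=P[T_p]c(W)$.

\subsection{Algebraic equivalence}

Let $U$ be a finite dimensional $2$-adic representation of $G_F$. Let $U^{\ab}$ be the sum of the images of all $G_F$-equivariant maps $V_2B\to U$, where $B$ runs over the abelian varieties over $F$, and let $U^{\tr}:=U/U^{\ab}$. Both constructions are additive functors of $U$. The representation $U^{\ab}$ is a quotient of a single $V_2B$, and hence a direct summand of it by the semisimplicity theorem of Faltings \cite{Fa}.

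\begin{definition}
A null-homologous $k$-cycle $Z$ on $Y$ is \emph{transcendental} if $\AJ(Z)$ has non-zero image in $H^1(F,U^{\tr})$, where $U=H_{2k+1}(\bar Y,\Q_2)(-k)$.
\end{definition}

\begin{lemma}\label{lem:alg}
A transcendental cycle has infinite order in $\Gr_k(Y_{\Qb})$.
\end{lemma}

\begin{proof}
Suppose that $mZ$ is algebraically trivial over $\Qb$ for some $m\geq1$. Over a finite extension $F'$ of $F$ we can write $mZ=\Gamma_*D$, where $D$ is a null-homologous divisor on a smooth projective curve $S$ and $\Gamma$ is a correspondence. Regarding $S$ as a scheme over $F$ and pushing forward to $Y$, we obtain the same kind of expression over $F$ for $m[F':F]Z$. The class of this cycle thus comes from $H^1(F,V_2B)$, where $B$ is the Picard variety of $S$ over $F$. It vanishes in $H^1(F,U^{\tr})$.
\end{proof}

\subsection{The residue}

Fix an element $\sigma$ of the inertia group at $\ell$ which maps to a generator of its tame quotient $\Z_2(1)$. The curve $X$ has semistable reduction at $\ell$. Hence inertia acts on $H_1(\bar X,\Z_2)$ through $\Z_2(1)$, and $(\sigma-1)^2=0$ on this module \cite[Exp.~IX]{SGA7}. It follows that $\sigma$ is unipotent on $V$, and that $\sigma^2$ is trivial on $J[2]$ and on $L/2L$.

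Let $F$ be a number field which is unramified at $\ell$, so that $\sigma\in G_F$.

\begin{definition}
The \emph{residue} of a class $\kappa\in H^1(F,L)$ is $\partial\kappa:=\kappa(\sigma^2)\in L/2L$.
\end{definition}

This does not depend on the cocycle representing $\kappa$. The map $\partial$ is additive, and it commutes with the operators $P[T_p]$ and with restriction to larger fields unramified at $\ell$. Put $L^{\ab}:=L\cap V^{\ab}$ and $L^{\tr}:=L/L^{\ab}$.

\begin{lemma}\label{lem:abres}
The residue vanishes on the image of $H^1(F,L^{\ab})$.
\end{lemma}

\begin{proof}
Realise $V^{\ab}$ as a direct summand of $V_2B$. By the semistable reduction theorem, $(\sigma^m-1)^2=0$ on $V_2B$ for some $m\geq 1$. Since $\sigma$ is unipotent on $V^{\ab}$, we get $(\sigma-1)^2=0$ on $V^{\ab}$.

Let $F_\lambda$ be the completion of $F$ at the chosen place above $\ell$. The torsion subgroups of $B(F_\lambda)$ and $B^\vee(F_\lambda)$ are finite, so $H^0(F_\lambda,V_2B)=0$ and, by local duality, $H^2(F_\lambda,V_2B)=0$. As $\ell\neq2$, the local Euler characteristic formula gives $H^1(F_\lambda,V_2B)=0$. Thus $H^1(F_\lambda,V^{\ab})=0$.

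If $\kappa$ is a cocycle with values in $L^{\ab}$, it follows that $\kappa(\sigma)\in(\sigma-1)V^{\ab}$, and so $\kappa(\sigma)$ is fixed by $\sigma$. Therefore $\kappa(\sigma^2)=(1+\sigma)\kappa(\sigma)=2\kappa(\sigma)\in 2L$.
\end{proof}

\subsection{An annihilator for torsion classes}

\begin{proposition}\label{prop:crit}
Let $F$ be a number field in which $\ell$ is unramified and $q$ splits completely. If $\kappa\in H^1(F,L)$ has trivial image in $H^1(F,V^{\tr})$, then $\cE[T_q]^2\,\partial\kappa=0$.
\end{proposition}

\begin{proof}
Define
\[
R(x):=\prod_{u_1,u_2,u_3}(qx-u_1u_2u_3)\in\Z[t_1,t_2,t_3][x],
\]
where $u_i$ runs over the two roots of $u^2-t_iu+q$. Let $t_i$ act on $L$ by $T_q$ on the $i$-th factor. These operators commute with $G_F$, and therefore preserve $L^{\ab}$. By the Eichler--Shimura relation, a Frobenius element $\Frob_q\in G_F$ satisfies $R(\Frob_q)=0$ on $L$, hence also on $V^{\tr}/L^{\tr}$. Consequently $R(1)$ kills $H^0(F,V^{\tr}/L^{\tr})$.

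This group surjects onto the kernel of $H^1(F,L^{\tr})\to H^1(F,V^{\tr})$ \cite[\S2]{Ta}. So $R(1)\kappa$ vanishes in $H^1(F,L^{\tr})$, and comes from $H^1(F,L^{\ab})$. By Lemma \ref{lem:abres} we have $R(1)\partial\kappa=0$.

It remains to check that $R(1)\equiv\cE^2\pmod 2$. In characteristic $2$, write $t_i=z_i+z_i^{-1}$. For any invertible $w$ we have
\[
\prod_{\pm,\pm}(1+w^{\pm1}z_3^{\pm1})=(wz_3+w^{-1}z_3^{-1})(wz_3^{-1}+w^{-1}z_3)=(t_3+w+w^{-1})^2.
\]
Taking $w=z_1z_2$ and $w=z_1z_2^{-1}$, we find that $R(1)$ is the square of
\[
(t_3+z_1z_2+z_1^{-1}z_2^{-1})(t_3+z_1z_2^{-1}+z_1^{-1}z_2)=t_3^2+t_1t_2t_3+t_1^2+t_2^2=\cE. \qedhere
\]
\end{proof}

\section{The residue of the diagonal}\label{s:residue}

\subsection{Semistable curves}

Let $K$ be a complete discretely valued field with uniformiser $\varpi$, whose residue field is algebraically closed of odd characteristic. Let $S$ be a smooth projective geometrically connected curve over $K$ with a semistable model. The completed local ring at a node $s$ of the special fibre has the form $\cO_K[[x,y]]/(xy-\varpi^{n_s})$, and $n_s$ is called the thickness of $s$. Over $\bar K$, the first cohomology group of the annulus at $s$ with coefficients in $\F_2$ is generated by the Kummer class of $x$. Restriction to this annulus defines a linear form
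\[
\res_s:H^1(\bar S,\F_2)\longrightarrow\F_2.
\]
If $\rho\in G_K$ maps to a generator of $\Z_2(1)$, then the Picard--Lefschetz formula \cite[Exp.~IX and XV]{SGA7} reads
\begin{equation}\label{eq:PL}
((\rho-1)\beta)\cdot\beta'=\sum_s n_s\res_s(\beta)\res_s(\beta'),\qquad \beta,\beta'\in H^1(\bar S,\F_2),
\end{equation}
where the dot is the cup product. Moreover, $\res:=(\res_s)_s$ maps $H^1(\bar S,\F_2)$ onto the first homology group of the dual graph with coefficients in $\F_2$.

Let $K_0$ be the completion of the maximal unramified extension of $\Q_\ell$. We use the model of $X$ over $\cO_{K_0}$ given by Deligne and Rapoport \cite[VI.6.9]{DeRa}. Its special fibre consists of two copies of $X_0(M)$. They cross at the set $\Sigma$ of isomorphism classes of pairs $(E,C)$, with $E$ a supersingular elliptic curve over $\bar\F_\ell$ and $C$ a cyclic subgroup of order $M$. The thickness of $s=(E,C)$ is $n_s=|\Aut(E,C)|/2$, and the cusp $e$ reduces to a smooth point. Writing $H:=H^1(\bar X,\F_2)$, we obtain a surjection
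\begin{equation}\label{eq:res}
\res:H\longrightarrow\F_2[\Sigma]^0
\end{equation}
onto the divisors of degree zero. It is equivariant for $T_q$, which acts on the target by sending a point to the sum of its $q+1$ quotients by subgroups of order $q$ \cite[\S3]{Ri90}.

\subsection{The formula}

We regard elements of $L/2L$ as trilinear forms on $H$.

\begin{proposition}\label{prop:diag}
Suppose that $X$ has genus at least $2$. For all $\alpha_1,\alpha_2,\alpha_3\in H$, we have
\[
(\partial c(\Delta))(\alpha_1,\alpha_2,\alpha_3)=\sum_{s\in\Sigma}n_s\res_s(\alpha_1)\res_s(\alpha_2)\res_s(\alpha_3).
\]
\end{proposition}

Put $\varpi=\sqrt\ell$, $K=K_0(\varpi)$, and $\rho=\sigma^2$. Over $K$ the node $s$ has thickness $2n_s$. The group $G_K$ is an extension of $\Z_2(1)$, generated by $\rho$, by a group of order prime to $2$, and it acts trivially on $H$. For an $\F_2$-vector space $U$ with trivial action, we identify $H^1(K,U)$ with $U$ by evaluating at $\rho$. Every $\alpha\in H$ has a unique lift $\tilde\alpha\in H^1(X_K,\F_2)$ which vanishes at $e$, and $\tilde\alpha$ depends linearly on $\alpha$. The proof of the proposition rests on two lemmas.

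\begin{lemma}\label{lem:cup}
The value $(\partial c(\Delta))(\alpha_1,\alpha_2,\alpha_3)$ is equal to
\[
\tilde\alpha_1\cup\tilde\alpha_2\cup\tilde\alpha_3\in H^3(X_K,\F_2)=H^1(K,H^2(\bar X,\F_2))=\F_2.
\]
In particular, it is symmetric in $\alpha_1,\alpha_2,\alpha_3$.
\end{lemma}

\begin{proof}
Let $\xi\in H^3(X_K^3,\F_2)$ be the external product of the $\tilde\alpha_i$, and consider
\[
\mathrm{cl}(\Delta^\circ)\cup\xi\in H^7(X^3_K,\F_2)=H^1(K,H^6(\bar X^3,\F_2))=\F_2.
\]
The Hochschild--Serre spectral sequence is multiplicative, so this is the pairing of $c(\Delta)(\rho)$ with $\alpha_1\otimes\alpha_2\otimes\alpha_3$. By the projection formula, it is also the sum of the restrictions of $\xi$ to the components of $\Delta^\circ$. On every component other than $\Delta$ some coordinate is constant and equal to $e$, so that $\xi$ restricts to zero. The restriction to $\Delta$ is the triple cup product.
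\end{proof}

\begin{lemma}\label{lem:cover}
Let $0\neq\alpha\in H$, and let $\pi:X'\to X_K$ be the \'etale double cover defined by $\tilde\alpha$. The normalisation in $X'$ of the model of $X_K$ is semistable. If $\res_s(\alpha)=0$, it has two nodes of thickness $2n_s$ above $s$. If $\res_s(\alpha)=1$, it has a single node $s'$ above $s$, of thickness $n_s$, and $\res_{s'}(\beta)=\res_s(\pi_*\beta)$ for all $\beta\in H^1(\bar X',\F_2)$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the completed local ring of the model of $X_K$ at a closed point. Then $\Lambda[1/\varpi]$ is a principal ideal domain and $\Lambda^\times$ is $2$-divisible. Over $\Lambda[1/\varpi]$, the cover is therefore obtained by extracting a square root of $\varpi^b$ at a smooth point, and of $x^a\varpi^b$ at a node $s$. Here $a,b\in\{0,1\}$ and $a=\res_s(\alpha)$.

The orders of $x$ along the two branches through $s$ are $0$ and $2n_s$. Thus, at any closed point, $b=1$ if and only if the cover is ramified along one, or equivalently all, of the branches of the special fibre through that point. Since the special fibre is connected, $b$ is the same at all points. It is $0$ at the reduction of $e$, because the cover splits over $e$.

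Hence the normalisation is \'etale except at the nodes with $a=1$. At such a node it is given by $\cO_K[[x',y']]/(x'y'-\varpi^{n_s})$, with $x'^2=x$ and $y'^2=y$. The last assertion holds because the norm of $x'$ is $-x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:diag}]
Assume first that $\alpha_1\cdot\alpha_2=\alpha_1\cdot\alpha_3=0$. We may suppose that $\alpha_1\neq0$. Let $\pi:X'\to X_K$ be the cover defined by $\tilde\alpha_1$. The boundary maps of the exact sequence
\begin{equation}\label{eq:gysin}
0\longrightarrow\F_2\longrightarrow\pi_*\F_2\longrightarrow\F_2\longrightarrow0
\end{equation}
are given by the cup product with $\tilde\alpha_1$. By our assumption, there are $\beta_2,\beta_3\in H^1(\bar X',\F_2)$ with $\pi_*\beta_i=\alpha_i$. Moreover, $\tilde\alpha_1\cup\tilde\alpha_2$ vanishes on $\bar X$, and so corresponds to an element $\delta\in H^1(K,H)=H$. We claim that
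\begin{equation}\label{eq:delta}
\pi^*\delta=(\rho-1)\beta_2.
\end{equation}

To see this, let $K_\infty$ be the $\Z_2(1)$-extension of $K$. Since $X$ and $X'$ are semistable over $K$, their cohomology over $K_\infty$ with coefficients in $\F_2$ agrees with their geometric cohomology. Injective resolutions of \eqref{eq:gysin} give a $\rho$-equivariant exact sequence of complexes $0\to I'\to I\to I''\to0$ computing cohomology over $K_\infty$. Cohomology over $K$ is computed by the mapping fibres of $\rho-1$ on these complexes. Choose a cocycle $b\in I^1$ representing $\beta_2$, and let $b''$ be its image in $I''$. Then $\tilde\alpha_2$ is represented by a pair $(b'',h'')$, where $h''$ has degree $0$ and $(\rho-1)b''=dh''$. Lift $h''$ to $h\in I^0$. The boundary of $\tilde\alpha_2$ is represented by the pair $(0,(\rho-1)b-dh)$. So $\delta$ is the class of the cocycle $(\rho-1)b-dh$ of $I'$, and \eqref{eq:delta} follows.

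By Lemma \ref{lem:cup}, the left hand side in the proposition is now
\[
\delta\cdot\alpha_3=\pi^*\delta\cdot\beta_3=((\rho-1)\beta_2)\cdot\beta_3.
\]
Apply \eqref{eq:PL} to $X'$. By Lemma \ref{lem:cover}, the nodes above a point $s$ with $\res_s(\alpha_1)=0$ have even thickness and contribute nothing. The node above a point $s$ with $\res_s(\alpha_1)=1$ contributes $n_s\res_s(\alpha_2)\res_s(\alpha_3)$. This proves the formula under our assumption.

In general, let $t$ be the difference of the two sides. It is a symmetric trilinear form which vanishes whenever one argument is orthogonal to the other two. Let $(e_i,f_i)$ be a symplectic basis of $H$. Then $t$ vanishes on all triples of basis vectors, except possibly the permutations of $(e_i,e_i,f_i)$ and $(f_i,f_i,e_i)$. Choose $j\neq i$. The vector $e_i+e_j$ is orthogonal to $e_i$ and to $f_i+f_j$, so
\[
0=t(e_i+e_j,\,e_i,\,f_i+f_j)=t(e_i,e_i,f_i).
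\]
In the same way $t(f_i,f_i,e_i)=0$. Hence $t=0$.
\end{proof}

\section{Supersingular isogenies}\label{s:isog}

\subsection{Points without short loops}

\begin{definition}
Let $n\geq1$. A point $(E,C)\in\Sigma$ is \emph{$n$-generic} if $\pm1$ are the only endomorphisms of $E$ which preserve $C$ and whose kernel is cyclic of order dividing $q^n$.
\end{definition}

Such a point has thickness $1$. We write $\omega(M)$ for the number of prime factors of $M$.

\begin{lemma}\label{lem:stable}
Let $E$ be an elliptic curve over $\bar\F_\ell$, and let $\gamma\notin\Z$ be an endomorphism of $E$ of discriminant $D$. Then $\gamma$ preserves at most $2^{\omega(M)}|D|^{1/2}$ cyclic subgroups of order $M$.
\end{lemma}

\begin{proof}
It suffices to prove the bound $2r^{v(D)/2}$ when $M=r^m$ for a prime $r$, where $v$ is the $r$-adic valuation. The subgroups in question correspond to the zeros in $\mathbb{P}^1(\Z/r^m\Z)$ of the binary form $w\mapsto\det(w,\gamma w)$ on the $r$-adic Tate module. This form has discriminant $D$. Write it as $r^af$ with $f$ primitive, and let $b=v(D)-2a$. If $m\leq a$, the number of zeros is at most $2r^a$. Otherwise it is $r^a$ times the number of zeros of $f$ modulo $r^{m-a}$, and we must show that the latter is at most $2r^{b/2}$.

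For $b=0$ this is Hensel's lemma. For $b>0$ the form $f$ represents a unit, and after a change of basis we are counting the roots modulo $r^{m-a}$ of a monic polynomial $(x-\theta)(x-\theta')$ with $v(\theta-\theta')=b/2$. For such a root $x$, one of $v(x-\theta)$ and $v(x-\theta')$ is at most $b/2$, so the other is at least $m-a-b/2$. This leaves at most $2r^{b/2}$ residue classes.
\end{proof}

\begin{proposition}\label{prop:generic}
The set $\Sigma$ contains an $n$-generic point in each of the following cases:
\begin{enumerate}
\item $M=1$ and $\ell-1\geq48\,q^n$;
\item $(\ell-1)M\geq2304\cdot2^{\omega(M)}q^{5n/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $(E,C)$ is not $n$-generic. Then $j(E)$ is $0$ or $1728$, or it is a root of $\Phi_{q^i}(x,x)$ for some $1\leq i\leq n$, where $\Phi_{q^i}$ is the modular polynomial. The polynomial $\Phi_{q^i}(x,x)$ has degree at most $2(q+1)q^{i-1}$. It is non-zero modulo $\ell$, since an elliptic curve whose $j$-invariant is transcendental over $\F_\ell$ has endomorphism ring $\Z$. As $q\geq3$, there are fewer than $4q^n$ possibilities for $E$.

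Each $E$ has fewer than $2q^n$ cyclic subgroups of order dividing $q^n$, and each of these is the kernel of at most $|\Aut(E)|\leq12$ endomorphisms. Those other than $\pm1$ are not integers, and their discriminants have absolute value at most $4q^n$. By Lemma \ref{lem:stable}, fewer than
\[
4q^n\cdot24q^n\cdot2^{\omega(M)+1}q^{n/2}=192\cdot2^{\omega(M)}q^{5n/2}
\]
points of $\Sigma$ fail to be $n$-generic. If $M=1$, fewer than $4q^n$ do. On the other hand, the mass formula of Eichler and Deuring gives $|\Sigma|\geq(\ell-1)M/12$.
\end{proof}

\subsection{A calculation in the tree}

For $Q\in\Z[t]$, put $Q^\boxtimes:=Q(t_1)Q(t_2)Q(t_3)$. Only the case $Q=1$ of the next result is needed for Theorems \ref{thm:twists} and \ref{thm:jac}.

\begin{proposition}\label{prop:tree}
Let $Q\in\Z[t]$ be monic of degree $m$, and suppose that $\Sigma$ contains a $(4m+18)$-generic point. Then $(Q^\boxtimes\cE^4)[T_q]\,\partial c(\Delta)\neq0$.
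\end{proposition}

\begin{proof}
Let $(E,C)$ be such a point. The cyclic subgroups of $E$ of $q$-power order are the vertices of a $(q+1)$-regular tree, whose root $o$ is the trivial subgroup. For a vertex $v$, let $\varphi_v$ be the corresponding quotient isogeny, and let $s_v\in\Sigma$ be the image of $(E,C)$ under $\varphi_v$. Then $T_q[s_v]=\sum_w[s_w]$, where $w$ runs over the neighbours of $v$.

The map $v\mapsto s_v$ is injective on the ball of radius $2m+9$ about $o$. Indeed, if $v$ and $w$ lie in this ball and $\iota:s_v\to s_w$ is an isomorphism, then $\hat\varphi_w\iota\varphi_v$ is an endomorphism of $E$ which preserves $C$ and has degree dividing $q^{4m+18}$. It is a power of $q$ times an endomorphism with cyclic kernel, so by genericity it equals $\pm q^i$. It follows that $\deg(\varphi_w)\,\iota\varphi_v=\pm q^i\varphi_w$. Since $\varphi_v$ and $\varphi_w$ have cyclic kernels, $v=w$. We identify the ball with its image in $\Sigma$. Note that the genus of $X$ is at least $|\Sigma|-1\geq3$.

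Choose three distinct branches $B_1,B_2,B_3$ of the tree, that is, connected components of the complement of $o$. Choose vertices $y_i,z_i\in B_i$ at distances $m+4$ and $m+5$ from $o$, and put $\phi_i:=[y_i]+[z_i]\in\F_2[\Sigma]^0$. By \eqref{eq:res} there are $\alpha_i\in H$ with $\res(\alpha_i)=\phi_i$. Put $\psi_i:=Q(T_q)\phi_i$. Both $\psi_i$ and $T_q^4\psi_i$ are supported in the ball. The divisor $\psi_i$ is supported in $B_i$, and $T_q^4\psi_i$ is supported in $B_i\cup\{o\}$. The coefficient of $o$ in $T_q^4\psi_i$ is $1$, because $t^4Q(t)$ is monic of degree $m+4$ and there is exactly one walk of that length from $y_i$ to $o$.

Let $\tau$ be the trilinear form $\sum_sn_s\phi(s)\phi'(s)\phi''(s)$ on $\F_2[\Sigma]$. We have
\[
\cE^4\equiv t_1^4t_2^4t_3^4+t_1^8+t_2^8+t_3^8\pmod2,
\]
and $T_q$ is self-adjoint. By Proposition \ref{prop:diag}, the value of $(Q^\boxtimes\cE^4)[T_q]\,\partial c(\Delta)$ on $(\alpha_1,\alpha_2,\alpha_3)$ is
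\[
\tau(T_q^4\psi_1,T_q^4\psi_2,T_q^4\psi_3)+\tau(T_q^8\psi_1,\psi_2,\psi_3)+\tau(\psi_1,T_q^8\psi_2,\psi_3)+\tau(\psi_1,\psi_2,T_q^8\psi_3).
\]
The last three terms vanish, because the $\psi_i$ have pairwise disjoint supports. Only the root contributes to the first term, and it has thickness $1$. The value is therefore $1$.
\end{proof}

\section{Infinite rank Griffiths groups}\label{s:final}

\subsection{The set of primes}

The field $\Q(J[2],\sqrt{-1})$ is unramified at $q$, while $\Q(\mu_q)$ is totally ramified at $q$. The two fields are thus linearly disjoint. Let $\cP$ be the set of primes $p\nmid 2qN$ whose Frobenius class in
\[
\Gal(\Q(J[2],\sqrt{-1})/\Q)\times\Gal(\Q(\mu_q)/\Q)
\]
is that of $(\Frob_q^2,1)$. It has positive density by Chebotarev's theorem. If $p\in\cP$, then $p\equiv1\pmod{4q}$, so $q$ splits in $\Q(\sqrt p)$. Furthermore, the Eichler--Shimura relation gives
\begin{equation}\label{eq:Tp}
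T_p=\Frob_q^2+\Frob_q^{-2}=T_q^2\qquad\text{on }J[2].
\end{equation}

\begin{proposition}\label{prop:main}
Under the assumptions of Proposition \ref{prop:tree}, let $p\in\cP$ and $F=\Q(\sqrt p)$. Then $Q^\boxtimes[T_q]\,c(\Delta_p)$ has non-zero image in $H^1(F,V^{\tr})$.
\end{proposition}

\begin{proof}
The cycle $\Delta_p^-$ is defined over $F$, and $c(\Delta_p)=c(\Delta_p^++\Delta_p^-)-2c(\Delta_p^-)$. Proposition \ref{prop:trace} and \eqref{eq:Tp} therefore give
\[
\partial c(\Delta_p)=\cE[T_p]\,\partial c(\Delta)=\cE[T_q]^2\,\partial c(\Delta)
\]
in $L/2L$. For $\kappa=Q^\boxtimes[T_q]\,c(\Delta_p)$, we obtain $\cE[T_q]^2\,\partial\kappa=(Q^\boxtimes\cE^4)[T_q]\,\partial c(\Delta)$. This is non-zero by Proposition \ref{prop:tree}, and Proposition \ref{prop:crit} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twists}]
If $N>2\cdot10^{10}$ is prime, then $q=3$ and $N-1\geq48\cdot3^{18}$. For general admissible $N$ we have $(\ell-1)M\geq2N/3$, while $q=O(\log N)$ and $2^{\omega(M)}=O(N^{1/2})$ with effective constants. So there is an effective $N_0$ such that condition (2) of Proposition \ref{prop:generic} holds with $n=18$ for all admissible $N\geq N_0$. In both cases $\Sigma$ contains an $18$-generic point.

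By Proposition \ref{prop:main} with $Q=1$, the cycle $\Delta_p^\circ$ is transcendental over $\Q(\sqrt p)$ for every $p\in\cP$. By Lemma \ref{lem:alg}, its class in $\Gr_1(X^3_{\Qb})\otimes\Q$ is non-zero. The group $G_\Q$ acts on these classes through the distinct characters $\chi_p$, so they are linearly independent.
\end{proof}

\subsection{Passage to abelian varieties}

Let $a:X^3\to J$ be the map $(x_1,x_2,x_3)\mapsto[x_1+x_2+x_3-3e]$, and put $Z_p:=a_*\Delta_p^\circ$.

\begin{lemma}\label{lem:J}
Under the assumptions of Proposition \ref{prop:main}, the push-forward of $Z_p$ by the endomorphism $Q(T_q)$ of $J$ is transcendental.
\end{lemma}

\begin{proof}
Its Abel--Jacobi class is the image of $\kappa=Q^\boxtimes[T_q]\,c(\Delta_p)$ under the exterior product $V\to(\bigwedge^3V_2J)(-1)$. A permutation of the factors of $X^3$ acts on $V$ by permuting the tensor factors and multiplying by the sign. Since $\Delta_p$ and $Q^\boxtimes$ are symmetric, the image of $\kappa$ in $H^1(F,V)$ is fixed by the antisymmetrising projector of $V$. This projector factors through the exterior product. The lemma thus follows from Proposition \ref{prop:main} and the functoriality of $U\mapsto U^{\tr}$.
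\end{proof}

By the theorem of Faltings, all the Galois representations $(\bigwedge^jV_2B)(-k)$ are semisimple. An injective map between direct sums of such representations is therefore split, and it induces an injection on the groups $H^1(F,U^{\tr})$. We use this observation repeatedly below.

\begin{lemma}\label{lem:allk}
Let $A$ be an abelian variety over $\Q$, and let $f:J\to A$ be a homomorphism over $\Q$. Suppose that $f_*Z_p$ is transcendental over $\Q(\sqrt p)$ for infinitely many $p$. Then for $1\leq k\leq\dim A-2$, cycles defined over real quadratic fields generate a subgroup of infinite rank in $\Gr_k(A_{\Qb})$.
\end{lemma}

\begin{proof}
Let $S\subset A$ be a curve over $\Q$ cut out by hyperplanes in some projective embedding. Its class $[S]\in(\bigwedge^2V_2A)(-1)$ is non-degenerate. The Pontryagin product with $k-1$ copies of $S$ is a correspondence over $\Q$, which acts on homology by the exterior product with $[S]^{k-1}$. By the hard Lefschetz theorem it is injective on $\bigwedge^3V_2A$, as $k-1\leq\dim A-3$. It therefore takes each transcendental cycle $f_*Z_p$ to a transcendental $k$-cycle, on which $G_\Q$ acts through $\chi_p$. These $k$-cycles are non-zero in $\Gr_k(A_{\Qb})\otimes\Q$ by Lemma \ref{lem:alg}, and they lie in distinct eigenspaces.
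\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jac}]
Choose a homomorphism $f:J\to A$ with finite kernel. It is injective on $\bigwedge^3V_2J$. We have seen that $\Sigma$ contains an $18$-generic point, so Lemma \ref{lem:J} with $Q=1$ shows that $f_*Z_p$ is transcendental for all $p\in\cP$. Now apply Lemma \ref{lem:allk}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Only finitely many algebraic integers of degree at most $d$ have all their conjugates in the interval $[-2\sqrt3,2\sqrt3]$. Let $Q\in\Z[t]$ be a monic polynomial vanishing at all of them, and let $m$ be its degree. Let $N>48\cdot3^{4m+18}$ be prime, so that $q=3$ and $\Sigma$ contains a $(4m+18)$-generic point by Proposition \ref{prop:generic}.

The Jacobian $J$ is isogenous to the product of the simple abelian varieties attached to the Galois orbits of newforms of level $N$. The dimension of each factor is the degree of the corresponding coefficient field. Hence $Q(T_3)$ kills every factor of dimension at most $d$, and its image $J'$ admits an isogeny onto a product $\prod_iA_i$ of simple abelian varieties of dimension greater than $d$.

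For $p\in\cP$, the image of $Z_p$ in $J'$ is transcendental, since by Lemma \ref{lem:J} its push-forward along $J'\subset J$ is. For a set $I$ of at most three indices, put $A_I:=\prod_{i\in I}A_i$. The map $\bigwedge^3V_2J'\to\bigoplus_I\bigwedge^3V_2A_I$ is injective. So for every $p\in\cP$, the image of $Z_p$ in some $A_I$ is transcendental. One set $I$ occurs for infinitely many $p$, and Lemma \ref{lem:allk} applies to $A=A_I$.
\end{proof}

\end{document}
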